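\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}[Theorem]
\theoremstyle{definition}
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem{Question}[Theorem]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\MM}{M}
\newcommand{\bMM}{\bar{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\Proof}{{\sl Proof.}\quad}
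\newcommand{\QED}{\hfill$\Box$\par\medskip}

\begin{document}

\title[Subvarieties of small slope]%
{Subvarieties of small slope \\ in the moduli space of stable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\MM_g$ be the moduli space of smooth complex curves of genus $g \geq 3$.
By a theorem of Diaz, a complete subvariety of $\MM_g$ has dimension at most
$g-2$, whereas the known examples have dimension about $\log_2 g$.
We show that $g-2$ is the exact threshold for a numerical weakening of
completeness. For every rational $\epsilon > 0$, a general point of $\bMM_g$
lies on a closed subvariety $Y$ of dimension $g-2$ such that
$\epsilon\lambda - \delta$ is semi-ample over $Y \cap \MM_g$. In particular,
$(\delta \cdot C) \leq \epsilon(\lambda \cdot C)$ for every irreducible curve
$C \subseteq Y$ which meets $\MM_g$. If $\epsilon$ is small, then no subvariety
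of dimension $g-1$ meeting $\MM_g$ has this property.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
\renewcommand{\theTheorem}{\Alph{Theorem}}

We work over $\CC$ and fix an integer $g \geq 3$. Varieties, and curves on them,
are irreducible. The Hodge class on $\bMM_g$ is denoted by $\lambda$, and the
class of the boundary by $\delta = \delta_0 + \cdots + \delta_{[g/2]}$.

Let $Y$ be a projective variety and $U$ an open subset of $Y$. In the terminology
of Moriwaki \cite{MoNef}, a $\QQ$-Cartier divisor is {\em nef over $U$} when its
degree is non-negative on every curve meeting $U$. It is {\em semi-ample over
$U$} when the sections of its multiples have no common zero in $U$; if $Y$ is not
normal, we take the sections on the normalization. The second property implies
the first. Moriwaki determined the divisors on $\bMM_g$ which are nef over
$\MM_g$ \cite{MoRB}, and those which are nef over the locus of curves with at most
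one node \cite{MoNef}. For instance, $s\lambda - \delta$ is nef over $\MM_g$
exactly when $s \geq 8 + 4/g$, which is the inequality of Cornalba--Harris
\cite{CH} and Xiao.

Our subject is how large the cone of such divisors can become when $\bMM_g$ is
replaced by a subvariety. For a closed subvariety $Y$ of $\bMM_g$ which has
positive dimension and meets $\MM_g$, put
\[
s(Y) = \inf \{ s \in \QQ \mid
\text{$(s\lambda - \delta)|_Y$ is nef over $Y \cap \MM_g$} \}
= \sup_{C} \frac{(\delta \cdot C)}{(\lambda \cdot C)},
\]
where $C$ runs over the curves in $Y$ which meet $\MM_g$. Thus $s(Y) = 0$ if and
only if $Y$ is a complete subvariety of $\MM_g$. Let $s_d(g)$ be the infimum of
$s(Y)$ over all such $Y$ of dimension $d$.

\begin{Problem}
\label{prob:intro}
For which $d$ is $s_d(g) = 0$?
\end{Problem}

This is the numerical form of the classical problem of finding the largest
dimension of a complete subvariety of $\MM_g$. Diaz \cite{Di} proved that this
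dimension is at most $g-2$, and Looijenga \cite{Lo} derived the bound from a
vanishing theorem for tautological classes. In the other direction, iterating
Kodaira's construction gives complete subvarieties of dimension $d$ only when $g$
is exponential in $d$, and their members are branched covers of curves of lower
genus. Through a general point of $\MM_g$, only complete curves are known (see
\cite{HM}, \cite{FL}, and \cite{CGO} for recent work on pointed curves).

Faber \cite{Fa} observed that the class $\lambda_g\lambda_{g-1}$, which has
dimension $g-2$, vanishes on the boundary. Faber and van der Geer \cite{FG}
searched in positive characteristic for a complete subvariety representing it.
Such numerical evidence has to be treated with care. For abelian varieties the
analogous class is $\lambda_g$, and over $\CC$ compact subvarieties are much
smaller than this class suggests (\cite{KS}, \cite{GMST}).

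The main result of this paper is the following.

\begin{Theorem}[cf. Theorem~\ref{thm:main}]
\label{thm:main:intro}
Let $D = a\lambda - \sum_{i} b_i\delta_i$ be a $\QQ$-divisor on $\bMM_g$ with
$a > 0$ and with arbitrary $b_i$. Then a general point of $\bMM_g$ lies on a
closed subvariety $Y$ of dimension $g-2$ such that $D|_Y$ is semi-ample over
$Y \cap \MM_g$.
\end{Theorem}

Since the Hodge bundle is nef, it is not hard to find subvarieties of dimension
$g-2$ on which $\delta/\lambda$ is small for one class of complete intersection
curves. The content of Theorem~\ref{thm:main:intro} is that the ratio can be made
small on all curves meeting $\MM_g$ at once. The dimension cannot be raised.

\begin{Theorem}[cf. Theorem~\ref{thm:converse}]
\label{thm:converse:intro}
There is a constant $c_g > 0$ such that $s(Y) \geq c_g$ for every closed
subvariety $Y$ of $\bMM_g$ which meets $\MM_g$ and has dimension at least $g-1$.
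\end{Theorem}

Theorem~\ref{thm:converse:intro} is a quantitative version of Looijenga's
argument. The two theorems together solve Problem~\ref{prob:intro} in every genus.

\begin{Corollary}[cf. Corollary~\ref{cor:threshold}]
For $1 \leq d \leq 3g-3$, we have $s_d(g) = 0$ if and only if $d \leq g-2$.
\end{Corollary}

By Noether's formula, Theorem~\ref{thm:main:intro} gives families with $g-2$
moduli in which every non-isotrivial, generically smooth one-parameter subfamily
$f$ satisfies $(\omega_f^2) \geq (12 - \epsilon)\deg f_*\omega_f$. The value $12$
characterizes smooth fibrations. Because the theorem produces sections, it also
has an arithmetic consequence. For a smooth curve $C$ over $\bar{\QQ}$, let
$h_F(C)$ be its stable Faltings height and $\Delta(C)$ its normalized logarithmic
stable discriminant.

\begin{Corollary}[cf. Corollary~\ref{cor:arith}]
For every $\epsilon > 0$, there are a closed subvariety of $\MM_g$ of dimension
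$g-2$, defined over $\bar{\QQ}$, and a constant $c$ such that
$\Delta(C) \leq \epsilon h_F(C) + c$ for all of its $\bar{\QQ}$-points $C$.
\end{Corollary}

We do not settle the classical problem. Our subvarieties may meet the boundary,
and we do not know whether the infimum $s_{g-2}(g) = 0$ is attained for any
$g \geq 4$. The next question lies between that problem and
Theorem~\ref{thm:main:intro}.

\begin{Question}
Can $Y$ in Theorem~\ref{thm:main:intro} be chosen so that $Y \setminus \MM_g$ is
analytically contractible to finitely many points?
\end{Question}

\medskip
To prove Theorem~\ref{thm:main:intro}, we write a multiple of
$\lambda_g\lambda_{g-1}$ as the direct image of the highest non-zero power of a nef
divisor $L$ on $\PP(E) \times_{\bMM_g} \PP(E)$, where $E$ is the Hodge bundle. If
$L$ were semi-ample, its general fibers would be complete families of smooth
curves. The following general result is our substitute for these fibers. Here
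$\nu$ denotes the numerical dimension.

\begin{Theorem}[cf. Theorem~\ref{thm:fiber} and Theorem~\ref{thm:vertical}]
\label{thm:general:intro}
Let $W$ be a smooth projective variety, $A$ an ample divisor, and $L$ a nef
divisor with $0 < r = \nu(L) < \dim W$.
\begin{enumerate}
\item
For every $t \in \QQ$, the divisor $A - tL$ is ample on the intersection of $r$
general members of a suitable very ample linear system.
\item
Let $D$ be an effective divisor such that $\nu(L|_{D'}) < r$ for all components
$D'$ of $D$. Then, for some $t > 0$, the divisor $A + tL - D$ is semi-ample outside
a finite union of subvarieties $V$ with $\nu(L|_V) < r$.
\end{enumerate}
\end{Theorem}

It remains to show that the subvarieties $V$ in (2) either lie in the boundary or
have codimension at least $g-1$, so that the intersection in (1) avoids those which
matter. This is done in \S\ref{sec:hodge} by the Ax--Schanuel theorem.

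Several ideas come from earlier work. The proof of (1) combines a theorem of Datar
and Pingali \cite{DP} with a net of peak sections in the manner of Donaldson
\cite{Do}, and with a tropical degeneration of the kind used by Viro and by
Mikhalkin \cite{Mi}. The proof of (2) uses the theorems on asymptotic multiplier
ideals of Siu and of Demailly, Ein and Lazarsfeld (see \cite{La}). The curvature of
the Hodge bundle was applied to complete subvarieties in \cite{KS}, foliations by
constant periods in \cite{GK}, and the Ax--Schanuel theorem in \cite{GMST}. Our use
of the last is modelled on the study of the Betti map in \cite{ACZ} and \cite{Ga}.

\renewcommand{\theTheorem}{\arabic{section}.\arabic{Theorem}}

\section{Notation and preliminary facts}

\subsection{Semi-ampleness over an open set}
A sum of divisors which are semi-ample over $U$ is again semi-ample over $U$.
Ample divisors, and effective divisors supported outside $U$, have this property.

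\begin{Lemma}[cf. {\cite[\S1.1]{MoNef}}]
\label{lem:descent}
Let $\phi : Y' \to Y$ be a surjective and generically finite morphism of projective
varieties with $Y'$ normal, and $D$ a $\QQ$-Cartier divisor on $Y$. If $\phi^*(D)$
is semi-ample over $\phi^{-1}(U)$, then $D$ is semi-ample over $U$.
\end{Lemma}

\Proof
We may assume that $Y$ is normal. Sections of multiples of $\phi^*(D)$ descend to
the Stein factorization of $\phi$, so we may also assume that $\phi$ is finite. For
$y \in U$, some multiple of $\phi^*(D)$ has a section with no zero on the finite set
$\phi^{-1}(y)$. Its norm does not vanish at $y$.
\QED

\subsection{The numerical dimension}
Let $L$ be a nef divisor and $A$ an ample divisor on a projective variety $V$. Then
$\nu(L)$ is the largest integer $k$ with $(L^k \cdot A^{\dim V - k}) > 0$. It does
not depend on $A$, is unchanged under pull-back by a surjective morphism, and does
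not increase under restriction to a subvariety.

\subsection{The Hodge bundle}
\label{subsec:hodge}
Let $E$ be the Hodge bundle of a family of stable curves of genus $g$ over a
projective variety, and $\lambda_i = c_i(E)$. The bundle $E$ is nef. Mumford's
relation $c(E)c(E^{\vee}) = 1$ holds with rational coefficients \cite{Mu}, and in
particular $\lambda_g^2 = 0$. The restriction of $\lambda_g\lambda_{g-1}$ to the
boundary is zero \cite{Fa}.

We write $\PP(E)$ for the bundle of lines in $E^{\vee}$. The class
$\xi = c_1(\OO_{\PP(E)}(1))$ is nef. The direct image of $\xi^{g-1+i}$ is the part of
degree $i$ of $c(E^{\vee})^{-1}$, which is $\lambda_i$ by Mumford's relation.

\subsection{Two quoted theorems}

\begin{Theorem}[Datar--Pingali {\cite[Theorem~1.1]{DP}}]
\label{thm:DP}
Let $W$ be a smooth projective variety of dimension $N$, $\chi$ a K\"ahler form, and
$\alpha$ a K\"ahler class. Let $0 \leq k < N$ and $c > 0$. Assume that
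\[
\binom{N}{p} \int_V \alpha^{N-p} > c \binom{k}{p} \int_V \chi^{N-k} \alpha^{k-p}
\]
for all $p$ with $0 \leq p \leq k$ and all subvarieties $V$ of codimension $p$. Then
$\alpha$ contains a K\"ahler form $\Omega$ with
$\Omega^N \geq c\, \chi^{N-k} \wedge \Omega^k$.
\end{Theorem}

Indeed, their theorem solves $\Omega^N = c\,\chi^{N-k} \wedge \Omega^k + f\chi^N$,
where $f$ is the constant determined by integration, and $f > 0$ by the case $p=0$.
For $k = 0$ this is Yau's theorem.

\begin{Theorem}[Ax--Schanuel, {\cite[Theorem~A]{BCFN}}]
\label{thm:AS}
Let $G$ be a connected semisimple group and $P \to V$ an algebraic principal
$G$-bundle over a smooth variety, with a flat connection whose Galois group is $G$.
Let $R$ be an algebraic subvariety of $P$, and $\Lambda \subseteq R$ an irreducible
analytic set contained in a horizontal leaf. If $\dim R < \dim \Lambda + \dim G$,
then the projection of $\Lambda$ lies in an algebraic subvariety of $V$ over which
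the Galois group is a proper subgroup of $G$.
\end{Theorem}

We apply this to the Gauss--Manin connection. Its singularities are regular, so its
Galois group is the Zariski closure of the monodromy group. The identity component
of this closure is called the {\em connected monodromy group}. It is semisimple
\cite{DeH}, and it is a normal subgroup of the derived group of the generic
Mumford--Tate group \cite{An}.

\section{Complete intersections on which a nef divisor is small}

For sections $f = (f_1, \ldots, f_r)$ of a line bundle, let $Y_f$ denote the scheme
of their common zeros. This section is devoted to the following theorem.

\begin{Theorem}
\label{thm:fiber}
Let $W$ be a smooth projective variety of dimension $N$, $A$ an ample divisor, and
$L$ a nef divisor. Let $r$ be an integer with $1 \leq r < N$ and $\nu(L) \leq r$. For
every rational $\eta > 0$, there is a very ample divisor $H \in \ZZ L + \ZZ A$ such
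that $\eta A - L$ is ample on $Y_f$ for all $f$ in a non-empty Zariski open subset of
$H^0(W, H)^{r}$.
\end{Theorem}

For K\"ahler forms $\omega$ and $\Omega$, let
$\mu_1(\omega/\Omega) \geq \cdots \geq \mu_N(\omega/\Omega)$ be the eigenvalues of
$\omega$ with respect to $\Omega$. They are continuous functions on $W$. We first turn
the hypothesis $\nu(L) \leq r$ into a pointwise statement.

\begin{Lemma}
\label{lem:metric}
In the situation of Theorem~\ref{thm:fiber}, let $\theta > 0$. Then there are positive
integers $a$ and $b$, a projective embedding of $W$ with $\OO_W(1) = \OO_W(aL + bA)$,
and a K\"ahler form $\Omega \in c_1(aA)$, such that the restriction
$\omega \in c_1(\OO_W(1))$ of a Fubini--Study form satisfies
$\mu_{r+1}(\omega/\Omega) \leq \theta$ everywhere.
\end{Lemma}

\Proof
Fix $k_0$ such that $k_0A - L$ is nef, and put $C_0 = (r+1)(k_0+1)^r$. For a rational
number $\epsilon$ with $0 < \epsilon \leq 1$, put $L_{\epsilon} = L + \epsilon A$ and
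choose a K\"ahler form $\chi \in c_1(L_{\epsilon})$. If $V$ is a subvariety of
dimension $d > r$, then $(L^{r+1} \cdot A^{d-r-1} \cdot V) = 0$, and therefore
\[
(L_{\epsilon}^{r+1} \cdot A^{d-r-1} \cdot V)
= \epsilon \sum_{i=0}^{r} (L^i \cdot L_{\epsilon}^{r-i} \cdot A^{d-r} \cdot V)
\leq C_0\,\epsilon\, (A^d \cdot V).
\]
Hence Theorem~\ref{thm:DP} applies with $\alpha = c_1(A)$, $k = N-r-1$ and
$c = 1/(2C_0\epsilon)$. It gives a K\"ahler form $\Omega_0 \in c_1(A)$ with
$\chi^{r+1} \wedge \Omega_0^{N-r-1} \leq 2C_0\epsilon\, \Omega_0^N$. In terms of
eigenvalues, this implies
\[
\mu_{r+1}(\chi/\Omega_0)^{r+1} \leq 2\binom{N}{r+1} C_0\,\epsilon.
\]
Choose $\epsilon$ so small that $\mu_{r+1}(\chi/\Omega_0) \leq \theta/2$. By Tian's
theorem \cite{Ti}, the embeddings given by $aL_{\epsilon}$, for $a$ large and
divisible, have Fubini--Study forms $\omega_a$ such that $\omega_a/a$ converges
uniformly to $\chi$. Take $a$ with $\omega_a/a \leq 2\chi$, and put $b = a\epsilon$,
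$\omega = \omega_a$ and $\Omega = a\Omega_0$.
\QED

\begin{Lemma}
\label{lem:current}
Let $T$ be a closed positive current of bidimension $(1,1)$ on a complex manifold, and
$u$ a smooth real function. Then the measure
$\ii\,\partial u \wedge \bar{\partial}u \wedge T$ has no mass on $\{ u = 0 \}$.
\end{Lemma}

\Proof
Put $\gamma_t(x) = \sqrt{x^2 + t^2}$ for $0 < t \leq 1$. Then $|\gamma_t'| \leq 1$,
$\gamma_t'' \geq 0$ and $\gamma_t''(0) = 1/t$. For a test function $\varphi \geq 0$,
Stokes' theorem gives
\[
\int \varphi\, \gamma_t''(u)\, \ii\,\partial u \wedge \bar{\partial}u \wedge T
= \int \gamma_t(u)\, \ii\,\partial\bar{\partial}\varphi \wedge T
- \int \varphi\, \gamma_t'(u)\, \ii\,\partial\bar{\partial}u \wedge T.
\]
The right side is bounded independently of $t$. Thus the integral of
$\varphi\, \ii\,\partial u \wedge \bar{\partial}u \wedge T$ over $\{ u = 0 \}$ is
$O(t)$ for every $t$, and so it is zero.
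\QED

In the next proposition it is essential that the constant does not depend on the
embedding.

\begin{Proposition}
\label{prop:net}
There is an integer $C_N$, depending only on $N$, with the following property. Let $W$
be a smooth subvariety of dimension $N$ of a projective space, $\omega$ the restriction
of a Fubini--Study form, and $\Omega$ a K\"ahler form on $W$ with rational class. Let
$1 \leq r < N$, and assume that $\mu_{r+1}(\omega/\Omega) \leq \theta$ for a rational
number $\theta$. Then, for $l \gg 0$, the class $C_N\theta[\Omega] - [\omega]$ is ample
on $Y_f$ for all $f$ in a non-empty Zariski open subset of $H^0(W, \OO_W(l))^r$.
\end{Proposition}

\Proof
Let $d$ be the Fubini--Study distance on the ambient space, normalized to have diameter
$\pi/2$. For $a \in W$, choose a unit vector $\hat{a}$ representing $a$, and put
$s_a = \langle\ \cdot\ , \hat{a} \rangle \in H^0(W, \OO_W(1))$. Then
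\[
\Vert s_a \Vert(x) = \cos d(x, a).
\]
Multiplying $\omega$ and $\Omega$ by a common constant, we regard them as Hermitian
forms with $\omega(\zeta) = |\zeta|^2$ for tangent vectors $\zeta$. This does not
affect the inequalities to be proved.

Let $\rho > 0$ be small. The implied constants in $O(\cdot)$ may depend on $W$, on the
embedding and on $\Omega$. The constants called $c$ and $C_1$ will depend only on $N$.

For $z \in W$, represent a point $x$ near $z$ by $\hat{z} + x'$ with
$x' \perp \hat{z}$, and let $w_z(x)$ be the orthogonal projection of $x'$ to $T_zW$.
The chart $w_z$ is an isometry on the ball of radius $4\rho$ about $z$, up to a factor
$1 + O(\rho)$. In this affine space, $s_a$ is a constant multiple of
$1 + \langle x', a' \rangle$. Hence, for $a$, $b$ and $x$ in the ball and
$\zeta \in T_xW$,
\begin{equation}
\label{eqn:dlog}
d\log(s_a/s_b)(\zeta)
= \langle dw_z(\zeta),\, w_z(a) - w_z(b) \rangle + O(\rho^2)|\zeta|.
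\end{equation}
These estimates are uniform in $z$ because $W$ is compact.

Let $S$ be a maximal subset of $W$ whose points have mutual distances at least $\rho$.
Two points of $S$ are called neighbors if their distance is less than $3\rho$. For
small $\rho$, the number of neighbors of a point is bounded in terms of $N$. For each
$z \in S$, diagonalize $\omega$ and $\Omega$ simultaneously at $z$, and let
$K_z \subseteq T_zW$ be spanned by eigenvectors belonging to
$\mu_{r+1}, \ldots, \mu_N$. The orthogonal projection $\pr_z$ onto $K_z$ satisfies
\begin{equation}
\label{eqn:proj}
|\pr_z(\zeta)|^2 \leq \theta\, \Omega(\zeta) \qquad (\zeta \in T_zW).
\end{equation}

\begin{Claim}
\label{claim:points}
There are $c > 0$ and points $a_{i,z} \in W$ $(1 \leq i \leq r,\ z \in S)$ with
$d(a_{i,z}, z) < \rho/4$ which have the following property. Let $z_0 \in S$, and for
each $i$ let $z_i \neq z_i'$ be neighbors of $z_0$. Then the vectors
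$v_i = \rho^{-1}\bigl(w_{z_0}(a_{i,z_i}) - w_{z_0}(a_{i,z_i'})\bigr)$ satisfy
\[
\dist\bigl(v_i,\ K_{z_0} + \CC v_1 + \cdots + \CC v_{i-1}\bigr) \geq c
\qquad (i = 1, \ldots, r).
\]
\end{Claim}

We choose the points one at a time, first all those with $i=1$, then all those with
$i=2$, and so on. When $a_{i,z}$ is to be chosen, consider the inequalities in which it
is the last point to be fixed. Their number is bounded in terms of $N$. Each of them
excludes, in one chart $w_{z_0}$, the $c\rho$-neighborhood of an affine subspace of
complex dimension at most $(N-r) + (i-1) \leq N-1$. This removes from the ball of radius
$\rho/4$ about $z$ a proportion of its volume which is at most $c^2$ times a constant
depending on $N$. So a choice is possible if $c$ is small in terms of $N$. This proves
the claim.

\medskip
Put $S_i = \{ a_{i,z} \mid z \in S \}$. Let $\Pi$ be the closed set of points
$x \in W$ which, for every $i$, have at least two nearest points in $S_i$.

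\begin{Claim}
\label{claim:pointwise}
There is an integer $C_1$ such that the following holds for small $\rho$. Let
$x \in \Pi$, let $a_i \neq b_i$ be points of $S_i$ nearest to $x$, and put
$u_i = \log |s_{a_i}/s_{b_i}|^2$. Then, for all $\zeta \in T_xW$,
\[
\omega(\zeta) \leq 2C_1\theta\, \Omega(\zeta)
+ 4C_1\rho^{-2} \sum_{i=1}^r |\partial u_i(\zeta)|^2.
\]
\end{Claim}

Choose $z_0 \in S$ with $d(x, z_0) < \rho$. Then $a_i$ and $b_i$ lie within $5\rho/4$
of $x$, so they are of the form $a_{i,z_i}$ and $a_{i,z_i'}$ for distinct neighbors
$z_i$, $z_i'$ of $z_0$. The corresponding vectors $v_i$ have length at most $7$. By
Claim~\ref{claim:points}, together with an orthonormal basis of $K_{z_0}$ they form a
basis of $T_{z_0}W$ whose determinant has absolute value at least $c^r$. Hence there is
$C_1$ with
\[
|\zeta|^2 \leq C_1 \Bigl( |\pr_{z_0}(\zeta)|^2
+ \sum_{i=1}^r |\langle \zeta, v_i \rangle|^2 \Bigr)
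\qquad (\zeta \in T_{z_0}W).
\]
Now let $\zeta \in T_xW$, and apply this to $dw_{z_0}(\zeta)$. By \eqref{eqn:dlog} and
\eqref{eqn:proj},
\[
(1 - O(\rho))\, |\zeta|^2 \leq (1 + O(\rho))\, C_1\theta\, \Omega(\zeta)
+ 2C_1\rho^{-2} \sum_{i=1}^r |\partial u_i(\zeta)|^2,
\]
and the claim follows.

\medskip
Fix such a $\rho$. For $l \geq 1$, put $f^{(l)}_i = \sum_{a \in S_i} s_a^l$ and
$Y^{(l)} = Y_{f^{(l)}}$.

\begin{Claim}
\label{claim:nef}
For $l \gg 0$, every curve $C \subseteq Y^{(l)}$ satisfies
$\int_C \omega \leq 3C_1\theta \int_C \Omega$.
\end{Claim}

Suppose that there are curves $C_l \subseteq Y^{(l)}$ violating this for infinitely
many $l$. A subsequence of the currents $[C_l]/\int_{C_l}\Omega$ converges to a closed
positive current $T$ with
\[
\int \Omega \wedge T = 1 \quad\text{and}\quad \int \omega \wedge T \geq 3C_1\theta.
\]
If $x$ has only one nearest point $a$ in $S_i$, then the term $s_a^l$ dominates the
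others on a fixed neighborhood of $x$, and $f_i^{(l)}$ has no zero there for
$l \gg 0$. Thus $T$ is supported on $\Pi$.

Divide $\Pi$ into finitely many Borel sets, on each of which one choice of nearest
points $(a_i, b_i)_{i}$ is valid. The functions $u_i$ are smooth near such a set and
vanish on it. By Lemma~\ref{lem:current}, the measures
$\ii\,\partial u_i \wedge \bar{\partial}u_i \wedge T$ have no mass on it.
Claim~\ref{claim:pointwise} now gives $\int \omega \wedge T \leq 2C_1\theta$, which is
a contradiction.

\medskip
By Claim~\ref{claim:nef}, the class $3C_1\theta[\Omega] - [\omega]$ is nef on
$Y^{(l)}$. So $4C_1\theta[\Omega] - [\omega]$ is ample on $Y^{(l)}$. Ampleness on the
fibers of a proper morphism is an open condition, with no flatness assumption
\cite[Theorem~1.2.17]{La}. Applying this to the family of all $Y_f$, we obtain the
proposition with $C_N = 4C_1$.
\QED

{\bf The proof of Theorem~\ref{thm:fiber}:}\
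Apply Lemma~\ref{lem:metric} and Proposition~\ref{prop:net} with $\theta = \eta/C_N$,
and put $H = l(aL + bA)$. For general $f$, the divisor $\eta aA - (aL + bA)$ is ample on
$Y_f$. Hence so is $\eta A - L$.
\QED

\section{Base loci and numerically vertical divisors}

\begin{Theorem}
\label{thm:vertical}
Let $W$ be a smooth projective variety of dimension $N$, $A$ an ample divisor, and $L$
a nef divisor with $0 < r = \nu(L) < N$. Let $D$ be an effective divisor with
$(L^r \cdot A^{N-r-1} \cdot D) = 0$. Then there are an integer $t > 0$ and a closed
subset $\Sigma$ of $W$ with the following properties.
\begin{enumerate}
\item
$A + tL - D$ is semi-ample over $W \setminus \Sigma$.
\item
$\nu(L|_V) < r$ for every irreducible component $V$ of $\Sigma$.
\end{enumerate}
\end{Theorem}

\Proof
Put $n = N - r$. For positive integers $t$, put
\[
A_t = \Bigl( \frac{1}{2} - \frac{1}{4t} \Bigr) A
\quad\text{and}\quad
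P_t = tL + A_t - D.
\]

\begin{Claim}
\label{claim:volume}
$\vol(P_t) \geq \binom{N}{r} \bigl(L^r \cdot (A/2)^n\bigr)\, t^r - O(t^{r-1})$ as
$t \to \infty$. In particular, $P_t$ is big for $t \gg 0$.
\end{Claim}

Choose $b$ such that $bA$ and $bA + D$ are very ample, and let $k$ be a multiple of
$4t$. Filtering by the order of vanishing along $D$, we get
\[
h^0(W, kP_t) \geq h^0\bigl(W, k(tL + A_t)\bigr)
- \sum_{j=0}^{k-1} h^0\bigl(D, k(tL + A_t) - jD\bigr).
\]
Multiplication by a general section of $j(bA + D) + (k-j)bA$ shows that each term of
the sum is at most $h^0(D, k(tL + A_t + bA))$. Letting $k \to \infty$, we obtain
\[
\vol(P_t) \geq \bigl((tL + A_t)^N\bigr) - N \bigl((tL + A_t + bA)^{N-1} \cdot D\bigr).
\]
Since $\nu(L) = r$, the first term is
$\binom{N}{r}(L^r \cdot (A/2)^n)t^r + O(t^{r-1})$. The numerical dimension of $L$ on each
component of $D$ is less than $r$, so the second term is $O(t^{r-1})$. This proves the
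claim.

\medskip
Fix a very ample divisor $A'$ and a positive integer $q$ such that
$(q/2)A - K_W - NA'$ is ample. For $t \gg 0$, consider the asymptotic multiplier ideal
$\JJ_t = \JJ(q \cdot \Vert P_t \Vert)$. Since $P_{t+1} - P_t$ is ample, we have
$\JJ_t \subseteq \JJ_{t+1}$. Hence $\JJ_t$ is equal to a fixed ideal $\JJ$ for all large
$t$. Let $\Sigma$ be the zero set of $\JJ$.

The divisor
\[
\bigl( q(A + tL - D) - K_W - NA' \bigr) - qP_t = q(A - A_t) - K_W - NA'
\]
is ample. By Nadel vanishing and Castelnuovo--Mumford regularity
\cite[Proposition~9.4.26]{La}, the sheaf $\OO_W(q(A + tL - D)) \otimes \JJ_t$ is
globally generated. Thus (1) holds for all large $t$.

For (2), let $V$ be a component of $\Sigma$, with ideal $I_V$. Let $\mu : W' \to W$ be
the blowing-up of $I_V$, and write $I_V\OO_{W'} = \OO_{W'}(-F)$. Choose a rational number
$s$ with $0 < s \leq 1/q$ such that $G = \mu^*(A/2) - sF$ is ample. Note that $G$ does
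not depend on $t$. For $t$ large and $k$ sufficiently divisible, the subadditivity
theorem \cite[\S11.2.A]{La} shows that the base ideal of $|kqP_t|$ is contained in
\[
\JJ(kq \cdot \Vert P_t \Vert) \subseteq \JJ^k \subseteq I_V^k.
\]
Moreover, $tL + A/2 - P_t$ is $\QQ$-linearly equivalent to an effective divisor.
Therefore
\[
\vol(P_t) \leq \vol(t\mu^*L + G)
= \binom{N}{r} \bigl(\mu^*L^r \cdot G^n\bigr)\, t^r + O(t^{r-1}).
\]
Comparing this with Claim~\ref{claim:volume}, we find
\[
0 \geq \bigl(L^r \cdot (A/2)^n\bigr) - \bigl(\mu^*L^r \cdot G^n\bigr)
= s \sum_{j=0}^{n-1} \bigl(\mu^*L^r \cdot \mu^*(A/2)^j \cdot G^{n-1-j} \cdot F\bigr).
\]
All terms of the sum are non-negative, so $(\mu^*L^r \cdot G^{n-1} \cdot F) = 0$. As
$G$ is ample, $\mu^*L$ has numerical dimension less than $r$ on each component of $F$.
One of these components maps onto $V$, and (2) follows.
\QED

\section{Hodge classes on subvarieties of $\bMM_g$}
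\label{sec:hodge}

Let $\MM_g[3]$ be the moduli space of smooth curves with a level $3$ structure. It is
smooth and carries a universal curve. We begin with a statement on monodromy. For
divisors it is in \cite{FGP}, and the corresponding bound for loci of Jacobians with
extra endomorphisms is due to Ciliberto, van der Geer and Teixidor i Bigas \cite{CGT}.

\begin{Proposition}
\label{prop:monodromy}
Let $Z$ be a smooth locally closed subvariety of $\MM_g[3]$ with $\dim Z \geq 2g-1$.
Then the connected monodromy group of the first cohomology of the curves over $Z$ is
$\Sp_{2g}$.
\end{Proposition}

\Proof
If $Z$ lies in the hyperelliptic locus, then it is dense in a component of that locus,
and the assertion follows from \cite{AC}. So let $C$ be a non-hyperelliptic curve in $Z$.
Put $H = H^1(C, \CC)$ and $F = H^{1,0}$, and write $\langle\ ,\ \rangle$ for the cup
product. Let $\fg \subseteq \mathfrak{sp}(H)$ be the complex Lie algebra of the connected
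monodromy group. Let $h \in \mathfrak{sp}(H)$ act by $1/2$ on $H^{1,0}$ and by $-1/2$ on
$H^{0,1}$.

Being semisimple, $\fg$ is the annihilator of its invariant tensors. By the theorem of
the fixed part, these tensors form constant variations of Hodge structure on a finite
cover of $Z$. Hence $h$ normalizes $\fg$, and the differential of the period map sends
$T_CZ$ into the part $\fg^{-1}$ of $\fg$ which maps $H^{1,0}$ to $H^{0,1}$ and kills
$H^{0,1}$. This differential is injective because $C$ is not hyperelliptic. Thus
\begin{equation}
\label{eqn:dim}
\dim \fg^{-1} \geq 2g-1 = \dim H - 1.
\end{equation}

\begin{Claim}
\label{claim:hopf}
If $F_1$ and $F_2$ are non-zero subspaces of $F$ with
$\langle \fg^{-1}F_1, F_2 \rangle = 0$, then $\dim F_1 + \dim F_2 \leq g-1$.
\end{Claim}

The products of elements of $F_1$ and $F_2$ in $H^0(C, \omega_C^{\otimes 2})$ annihilate
$T_CZ$, so they span a space of dimension at most $g-2$. By Hopf's lemma, this span has
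dimension at least $\dim F_1 + \dim F_2 - 1$. This proves the claim.

\medskip
Suppose that $H_1$ is a proper non-zero subspace of $H$ stable under $\fg + \CC h$, with
Hodge numbers $(p, q)$. Replacing $H_1$ by its complex conjugate if necessary, we may
assume that $p \geq q$. Then $F_1 = F \cap H_1$ and $F_2 = F \cap H_1^{\perp}$ have
dimensions $p > 0$ and $g - q > 0$, which contradicts Claim~\ref{claim:hopf}. So
$\fg + \CC h$ acts irreducibly. It is therefore reductive, and its center consists of
scalars in $\mathfrak{sp}(H)$ and is zero. It follows that $h \in \fg$.

Now $H$ is a tensor product of irreducible representations of the simple factors of
$\fg$. Since $h$ has only two eigenvalues, it lies in a single factor $\fg_1$, and
$\fg^{-1} \subseteq \fg_1$. Write $H = H_1 \otimes M$, where $\fg_1$ acts on $H_1$ and the
other factors act on $M$. The cup product is the tensor product of non-degenerate
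invariant forms on $H_1$ and $M$. If $\dim M \geq 2$ and $0 \neq e \in M$, then
$F_1 = H_1^{1,0} \otimes e$ and $F_2 = H_1^{1,0} \otimes e^{\perp}$ contradict
Claim~\ref{claim:hopf}. Hence $\fg$ is simple.

By the classification of Satake and Deligne \cite[1.3.9]{DeS}, the pair $(\fg, H)$ is one
of the following:
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item
$\fg$ is $\mathfrak{sl}(H)$, $\mathfrak{so}(H)$ or $\mathfrak{sp}(H)$;
\item
$\fg = \mathfrak{sl}_{l+1}$, $H = \bigwedge^k \CC^{l+1}$ with $2 \leq k \leq l-1$, and
$\dim \fg^{-1} = l$;
\item
$\fg = \mathfrak{so}_{l+2}$, $H$ is a spin or half-spin representation, of dimension
$2^{[(l+1)/2]}$, and $\dim \fg^{-1} = l$.
\end{enumerate}
Since $\dim H \geq 6$, the inequality \eqref{eqn:dim} excludes (b) and (c). In (a), only
$\mathfrak{sp}(H)$ preserves a symplectic form.
\QED

We now fix the notation for the rest of the paper. Let $Z$ be a closed subvariety of
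$\bMM_g$ which meets $\MM_g$ and has dimension $m \geq 2g$. Let $Z'$ be the normalization
of a component of the inverse image of $Z$ in $\MM_g[3]$, and let $Z^{\circ}$ be the
complement in $Z \cap \MM_g$ of the image of the singular locus of $Z'$. If $Z = \bMM_g$,
then $Z^{\circ} = \MM_g$. Let $X^{\circ} \subseteq Z'$ be the inverse image of
$Z^{\circ}$.

The universal curve extends to a stable curve over the normalization of $\bMM_g$ in
$\MM_g[3]$ (see \cite{DeG}). By resolution of singularities, $X^{\circ}$ therefore has a
smooth projective compactification $X$ which carries a family of stable curves extending
the given one. The morphism $X \to Z$ is generically finite, and the inverse image of
$Z^{\circ}$ is $X^{\circ}$. Let $E$ be the Hodge bundle on $X$, and put
\[
\pi : W = \PP(E) \times_X \PP(E) \to X, \qquad
W^{\circ} = \pi^{-1}(X^{\circ}), \qquad L = \xi_1 + \xi_2,
\]
where $\xi_1$ and $\xi_2$ are the tautological classes of the two factors. Then $L$ is
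nef and $\pi$-ample. Fix an ample divisor $B$ on $X$. The divisor $A = L + \pi^*B$ is
ample. Finally, put
\[
r = 4g-3 \quad\text{and}\quad n = \dim W - r = m - 2g + 1,
\]
so that $1 \leq n \leq g-2$.

\begin{Lemma}
\label{lem:chern}
$(L^{r+1} \cdot A^{n-1}) = 0$ and $(L^r \cdot A^{n-1} \cdot \pi^*\delta) = 0$.
\end{Lemma}

\Proof
By \S\ref{subsec:hodge}, the class $\pi_*(L^k)$ is a linear combination of the products
$\lambda_i\lambda_j$ with $i + j = k - 2g + 2$. For $k > r$ these products vanish, since
$\lambda_g^2 = 0$. For $k = r$ the only one which can be non-zero is
$\lambda_g\lambda_{g-1}$. Expand $A^{n-1} = (L + \pi^*B)^{n-1}$. The first number is then
zero, and the second is a multiple of
$(\lambda_g\lambda_{g-1} \cdot B^{n-1} \cdot \delta) = 0$.
\QED

\begin{Theorem}
\label{thm:nondeg}
Let $V$ be a subvariety of $W$ which meets $W^{\circ}$ and has codimension at most $n$.
Then $\nu(L|_V) = r$.
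\end{Theorem}

\Proof
By Lemma~\ref{lem:chern}, it is enough to prove that $\nu(L|_V) \geq r$.

Let $\mathcal{H}$ be the first de Rham cohomology of the family over $X^{\circ}$, and
$F = E \subseteq \mathcal{H}$ its Hodge subbundle. The cup product identifies $E^{\vee}$
with $\mathcal{H}/F$. So a point of $W^{\circ}$ is a triple $(x, \ell_1, \ell_2)$, where
$\ell_1$ and $\ell_2$ are lines in $\mathcal{H}_x/F_x$. Let
$\beta_j(x, \ell_1, \ell_2)$ be the line in $\overline{F}_x$ which projects onto
$\ell_j$. In a local flat trivialization of $\mathcal{H}$ with fiber $H$, the pair
$\beta = (\beta_1, \beta_2)$ is a real analytic map to the space of pairs of lines in
$H$. Its fiber over $(\CC v_1, \CC v_2)$ is given by
\begin{equation}
\label{eqn:fiber}
\bar{v}_j \in F_x \quad\text{and}\quad \ell_j = \CC v_j \bmod F_x \qquad (j = 1, 2).
\end{equation}
Thus the fibers of $\beta$ are complex analytic sets. Let $\Theta$ be the curvature form
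of $L$ on $W^{\circ}$ for the Hodge metric.

\begin{Claim}
\label{claim:curvature}
$\Theta$ is semipositive, and its kernel is contained in the kernel of $d\beta$.
\end{Claim}

It suffices to treat one factor $\PP(E)$, and to work over the Siegel upper half space.
There a point is a pair $(\tau, [u])$ with $u \in \CC^g$, and the curvature form is a
positive multiple of
$\ii\,\partial\bar{\partial} \log\bigl({}^t\bar{u}\,(\operatorname{Im}\tau)^{-1}u\bigr)$.
The group $\Sp_{2g}(\RR)$ acts transitively on such pairs, preserves this form and
commutes with $\beta$. So we may assume that $\tau = \ii\,I$ and $u = e_1$.

Consider the tangent vector $(T, w)$, where $T$ is a symmetric matrix and $w \perp e_1$.
Put $y = Te_1/(2\ii)$, and let $y'$ be the component of $y$ orthogonal to $e_1$. Along
$(\tau + zT, e_1 + zw)$, the coefficient of $|z|^2$ in the above logarithm is
\[
|w|^2 + 2|y|^2 - 2\operatorname{Re}({}^t\bar{w}y) - |y_1|^2 = |w - y'|^2 + |y|^2.
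\]
This is non-negative, and it vanishes only if $Te_1 = 0$ and $w = 0$. Such vectors are
tangent to the submanifold $\{ \tau e_1 = \ii\,e_1,\ u = e_1 \}$. On this submanifold the
abelian variety has a fixed elliptic factor, and the line is the tangent line of that
factor. Hence $\beta$ is constant on it. This proves the claim.

\begin{Claim}
\label{claim:rank}
The restriction of $\Theta$ to $V$ has rank at least $r$ at some smooth point of
$V \cap W^{\circ}$.
\end{Claim}

The diagonal $\{ \ell_1 = \ell_2 \}$ has codimension $g-1 > n$, so it does not contain
$V$. Let $V^{\circ}$ be the set of smooth points of $V \cap W^{\circ}$ outside the
diagonal. The image of $V$ in $X$ has dimension at least $m - n = 2g-1$. By
Proposition~\ref{prop:monodromy}, the monodromy over $V^{\circ}$ is Zariski dense in
$G = \Sp(H)$. In particular, the Mumford--Tate group is $\GSp_{2g}$ at a very general
point of $V^{\circ}$.

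Suppose that the claim is false. By Claim~\ref{claim:curvature}, the real rank of $\beta$
on $V^{\circ}$ is at most $2(r-1)$ everywhere. Choose a point $y_0 \in V^{\circ}$ with
Mumford--Tate group $\GSp_{2g}$ near which this rank is constant. Near $y_0$, the fiber
of $\beta|_{V^{\circ}}$ through $y_0$ is a connected complex manifold $\Lambda$ with
\begin{equation}
\label{eqn:leaf}
\dim \Lambda > \dim V - r \geq 0.
\end{equation}
Take for $H$ the fiber of $\mathcal{H}$ at $y_0$, and write
$\beta(y_0) = (\CC v_1, \CC v_2)$. The vectors $v_1$ and $v_2$ span an isotropic plane
$U$, and the pairing between $U$ and $\overline{U}$ is non-degenerate.

Let $Q$ be the variety of triples $(F, \ell_1, \ell_2)$, where $F \subseteq H$ is a
Lagrangian subspace and $\ell_1$, $\ell_2$ are distinct lines in $H/F$. It is homogeneous
under $G$ and has dimension $g(g+1)/2 + 2g - 2$. Let $Q' \subseteq Q$ be defined by
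\eqref{eqn:fiber}. A Lagrangian subspace containing $\overline{U}$ meets $U$ only in $0$.
So $Q'$ is isomorphic to the Lagrangian Grassmannian of
$\overline{U}^{\perp}/\overline{U}$, which has dimension $(g-2)(g-1)/2$. Hence $Q'$ has
codimension $4g-3 = r$ in $Q$.

Let $P \to V^{\circ}$ be the principal $G$-bundle of symplectic isomorphisms
$p : H \to \mathcal{H}_x$, with the Gauss--Manin connection. The algebraic map
\[
P \to Q, \qquad (x, \ell_1, \ell_2, p) \mapsto p^{-1}(F_x, \ell_1, \ell_2)
\]
is $G$-equivariant, and therefore smooth. So the inverse image $R$ of $Q'$ has pure
dimension $\dim V + \dim G - r$. The horizontal lift of $\Lambda$ through the identity of
$H$ lies in $R$ by \eqref{eqn:fiber}, and $\dim R < \dim\Lambda + \dim G$ by
\eqref{eqn:leaf}. Apply Theorem~\ref{thm:AS} to a component of $R$ containing this lift.
We find that $\Lambda$ lies in a subvariety $V_1$ of $V^{\circ}$ whose connected
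monodromy group is a proper subgroup of $G$.

Since $y_0 \in V_1$, the generic Mumford--Tate group of $V_1$ is $\GSp_{2g}$. The
connected monodromy group of $V_1$ is thus normal in $G$, and so it is trivial. By the
theorem of the fixed part, the period map is constant on $V_1$. By Torelli's theorem,
$V_1$ lies in a fiber of $\pi$. But $\beta$ is injective on the fibers of $\pi$. Hence
$\Lambda$ is a point, contrary to \eqref{eqn:leaf}. This proves the claim.

\medskip
Near a singular fiber, the Hodge metric on $E$ dominates a continuous metric: it is
enough to integrate over a compact part of the smooth locus which contains an open subset
of every component. So the local weights of the metric on $L$ are bounded above, and
$\Theta$ extends to a closed positive current in $c_1(L)$. Let $\omega_A \in c_1(A)$ be a
K\"ahler form, and put $d = \dim V$. By Boucksom's theorem \cite{Bo}, the volume of a
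class is at least the integral of the top power of the absolutely continuous part of any
closed positive current in it. We apply this on a resolution of $V$. For rational
$\epsilon > 0$, it gives
\[
\bigl((L + \epsilon A)^d \cdot V\bigr)
\geq \int_{V^{\circ}} (\Theta + \epsilon\omega_A)^d
\geq \epsilon^{d-r} \int_{V^{\circ}} \Theta^r \wedge \omega_A^{d-r}.
\]
The last integral is positive by Claim~\ref{claim:rank}, while the left side is
$O(\epsilon^{d - \nu(L|_V)})$. Therefore $\nu(L|_V) \geq r$.
\QED

\section{The proof of the main theorem}

The case $Z = \bMM_g$ of the following theorem is Theorem~\ref{thm:main:intro}.

\begin{Theorem}
\label{thm:main}
Let $Z$ be a closed subvariety of $\bMM_g$ which meets $\MM_g$ and has dimension
$m \geq 2g$, and let $Z^{\circ}$ be the dense open subset defined in
\S\ref{sec:hodge}. Let $D = a\lambda - \sum_i b_i\delta_i$ be a $\QQ$-divisor with
$a > 0$. Then a general point of $Z$ lies on a closed subvariety $Y \subseteq Z$ of
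dimension $m - 2g + 1$ such that $D|_Y$ is semi-ample over $Y \cap Z^{\circ}$.
\end{Theorem}

\Proof
We keep the notation of \S\ref{sec:hodge}, and omit the symbols for pull-back.

\begin{Claim}
\label{claim:satake}
There is an integer $k > 0$ such that $k\lambda - B$ is semi-ample over $X^{\circ}$.
\end{Claim}

The class $\lambda$ is the pull-back of an ample class under the Torelli map from $X$ to
the Satake compactification of the moduli space of principally polarized abelian
varieties. The fibers of this map through points of $X^{\circ}$ are finite, by Torelli's
theorem and because the Jacobian of a smooth curve is indecomposable. Hence the Stein
factorization $\phi : X \to X^*$ restricts to an isomorphism from $X^{\circ}$ onto an
open subset of $X^*$, whose inverse image is $X^{\circ}$. For $k$ large and divisible,
$\phi_*\OO_X(-B) \otimes \OO_{X^*}(k\lambda)$ is globally generated. This proves the
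claim.

\medskip
Choose a positive integer $K$ such that $b = aK/(2k)$ satisfies $b \geq b_i$ for all $i$.
By Theorem~\ref{thm:nondeg} for $V = W$, we have $\nu(L) = r$. By Lemma~\ref{lem:chern},
Theorem~\ref{thm:vertical} applies to the effective divisor $K\delta$ on $W$. We obtain
$t$ and $\Sigma$ such that
\begin{equation}
\label{eqn:first}
A + tL - K\delta = B + (t+1)L - K\delta
\quad\text{is semi-ample over $W \setminus \Sigma$}.
\end{equation}
By Theorem~\ref{thm:nondeg}, every component of $\Sigma$ which meets $W^{\circ}$ has
codimension greater than $n$, that is, dimension less than $r$.

Next we apply Theorem~\ref{thm:fiber} with $\eta = 1/(t+2)$. It gives a very ample
divisor $H$ such that, for general $f \in H^0(W, H)^r$,
\begin{equation}
\label{eqn:second}
A - (t+2)L = B - (t+1)L \quad\text{is ample on $Y_f$}.
\end{equation}
By Bertini's theorem, $Y_f$ is a smooth variety of dimension $n$ which meets
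$W^{\circ}$. It is disjoint from the components of $\Sigma$ of dimension less than $r$.
Thus $Y_f \cap W^{\circ}$ does not meet $\Sigma$. Adding \eqref{eqn:first} and
\eqref{eqn:second}, we see that $2B - K\delta$ is semi-ample over $Y_f \cap W^{\circ}$ as
a divisor on $Y_f$. By Claim~\ref{claim:satake}, the same is true of
\[
D = \frac{a}{2k} \Bigl( 2(k\lambda - B) + (2B - K\delta) \Bigr)
+ \sum_i (b - b_i)\delta_i.
\]

Let $Y$ be the image of $Y_f$ in $Z$. The pull-back to $W$ of an ample class $\kappa$ on
$Z$ has numerical dimension $m \geq n$, so $(\kappa^n \cdot H^r) > 0$. Hence $Y_f \to Y$
is generically finite and $\dim Y = n$. By Lemma~\ref{lem:descent}, $D|_Y$ is semi-ample
over $Y \cap Z^{\circ}$.

Finally, the set of pairs $(w, f)$ with $w \in Y_f$ is a vector bundle over $W$. The
pairs in which $f$ is general in the above sense form a non-empty open subset of it,
whose image in $W$ is open. So the varieties $Y$ cover a dense open subset of $Z$.
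\QED

\begin{Theorem}
\label{thm:converse}
There is a constant $c_g > 0$ with the following property. Every closed subvariety $Y$ of
$\bMM_g$ which meets $\MM_g$ and has dimension $d \geq g-1$ contains a curve $C$ meeting
$\MM_g$ with $(\delta \cdot C) \geq c_g (\lambda \cdot C)$.
\end{Theorem}

\Proof
We work on the moduli stack, with rational coefficients. The class
$\kappa = 12\lambda - \delta$ is ample \cite{CH}. By Looijenga's theorem \cite{Lo},
$\kappa^{g-1}$ vanishes in the Chow ring of $\MM_g$. Let
$\rho_i : \widetilde{\Delta}_i \to \bMM_g$ be the normalizations of the boundary
components. They are smooth and proper stacks, and we can write
\[
\kappa^{g-1} = \sum_i (\rho_i)_*(\alpha_i)
\]
with cycle classes $\alpha_i$ of codimension $g-2$ on $\widetilde{\Delta}_i$.

Represent $\alpha_i$ by a smooth form and $\rho_i^*\kappa$ by a K\"ahler form. By
compactness, there is a constant $c$, depending only on $g$, such that
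\[
\bigl| (\alpha_i \cdot \rho_i^*\kappa^{d-g+1} \cdot \Gamma) \bigr|
\leq c\, (\rho_i^*\kappa^{d-1} \cdot \Gamma)
\]
for all $i$, all $d \geq g-1$ and all effective cycles $\Gamma$ of dimension $d-1$ on
$\widetilde{\Delta}_i$. Since $Y$ is not contained in the boundary, $\rho_i^*[Y]$ is such
a cycle. The projection formula therefore gives
\[
(\kappa^d \cdot Y) \leq c\, (\delta \cdot \kappa^{d-1} \cdot Y).
\]
Let $C$ be the intersection of $Y$ with $d-1$ general members of a very ample multiple of
$\kappa$. Then $C$ meets $\MM_g$ and $(\kappa \cdot C) \leq c\,(\delta \cdot C)$. So we
may take $c_g = 12/(c+1)$.
\QED

\begin{Corollary}
\label{cor:threshold}
For $1 \leq d \leq 3g-3$, we have $s_d(g) = 0$ if and only if $d \leq g-2$.
\end{Corollary}

\Proof
Theorem~\ref{thm:main}, applied to $Z = \bMM_g$ and $D = \epsilon\lambda - \delta$, gives
a subvariety $Y$ of dimension $g-2$ with $s(Y) \leq \epsilon$. Every subvariety of $Y$ of
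positive dimension which meets $\MM_g$ satisfies the same bound. Hence $s_d(g) = 0$ for
$d \leq g-2$. For $d \geq g-1$, Theorem~\ref{thm:converse} gives $s_d(g) \geq c_g$.
\QED

Let $C$ be a smooth curve of genus $g$ over a number field $K$ over which it has
semistable reduction. For a finite place $v$, let $\delta_v$ be the number of nodes in the
geometric special fiber of the minimal regular model, and $N(v)$ the order of the residue
field. We put
\[
\Delta(C) = \frac{1}{[K : \QQ]} \sum_v \delta_v \log N(v).
\]
This number is unchanged under extensions of $K$.

\begin{Corollary}
\label{cor:arith}
For every $\epsilon > 0$, there are a closed subvariety $Y$ of $\bMM_g$ of dimension
$g-2$, which is defined over $\bar{\QQ}$ and meets $\MM_g$, and a constant $c$ such that
\[
\Delta(C) \leq \epsilon\, h_F(C) + c
\qquad\text{for all $C \in (Y \cap \MM_g)(\bar{\QQ})$}.
\]
\end{Corollary}

\Proof
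Since $h_F$ is bounded below, we may assume that $\epsilon$ is rational. Apply the proof
of Theorem~\ref{thm:main} to $Z = \bMM_g$ and $D = (\epsilon/2)\lambda - \delta$. We may
take $X$ and $B$, and hence $W$ and $H$, to be defined over $\bar{\QQ}$. The suitable
tuples $f$ contain a non-empty Zariski open set, so one of them is defined over
$\bar{\QQ}$. The resulting $Y$ is then defined over $\bar{\QQ}$.

Let $h_{\lambda}$ and $h_{\delta}$ be Weil heights on $\bMM_g$ for $\lambda$ and $\delta$.
A height is bounded below outside the stable base locus of its divisor. Hence
$h_{\delta} \leq (\epsilon/2)h_{\lambda} + O(1)$ on $(Y \cap \MM_g)(\bar{\QQ})$. The number
$\Delta(C)$ is the sum of the non-archimedean local heights for $\delta$ given by the
moduli stack over $\ZZ$, and the archimedean local heights are bounded below. So
$\Delta \leq h_{\delta} + O(1)$. By Faltings' comparison of heights \cite{Fal}, the
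difference $h_F - h_{\lambda}$ is $O(\log(2 + |h_{\lambda}|))$, and thus
$h_{\lambda} \leq 2h_F + O(1)$. These three inequalities give the corollary.
\QED

\bigskip
\end{document}
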